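\documentclass[reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Disc}{Disc}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\renewcommand\P{\mathbb P}
\newcommand\E{\mathbb E}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cB{\mathcal B}
\newcommand\bB{\mathbf B}
\newcommand\bx{\mathbf x}
\newcommand\by{\mathbf y}
\newcommand\e{\mathrm e}
\renewcommand\d{\mathrm d}
\newcommand\eps{\varepsilon}
\newcommand\vphi{\varphi}
\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
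\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}
\newcommand{\set}[1]{\left\{ #1\right\}}

\begin{document}

\title[Eigenvalues of the multi-particle Anderson model]{Poisson statistics and simplicity of eigenvalues for the interacting multi-particle Anderson model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Poisson eigenvalue statistics for the Anderson model of $n\ge2$ interacting fermions or bosons, assuming localization only for the one-particle model. The interaction may have any strength and any power-law decay. If it decays exponentially, $n$ may grow like a power of the size of the box. We also prove, with no localization hypothesis, that all eigenvalues of the infinite volume $n$-particle Hamiltonian are almost surely simple. The limiting distribution of level spacings and the mean gap ratio are obtained as applications.
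\end{abstract}

\maketitle

\section{Introduction}

Let $n$ spinless particles, all fermions or all bosons, move in a common random potential on $\Lambda\subset\Z^d$. Their Hamiltonian is
\begin{equation}\label{defH}
H_\Lambda=\sum_{j=1}^n h_\Lambda^{(j)}+\sum_{i<j}w(x_i-x_j)\quad\text{on}\quad\cH_n(\Lambda),
\end{equation}
where $\cH_n(\Lambda)$ is the antisymmetric or the symmetric subspace of $\ell^2(\Lambda^n)$, the interaction $w\colon\Z^d\to\R$ is even and bounded, and $h^{(j)}_\Lambda$ acts on the $j$-th variable as
\begin{equation}
(h_\Lambda\vphi)(x)=-\sum_{y\in\Lambda,\ y\sim x}\vphi(y)+\omega_x\vphi(x).
\end{equation}
The sum is over nearest neighbors. The $\omega_x$ are independent, with a common density $\rho$ of compact support and finite total variation $\norm{\rho}_{BV}$. The uniform distribution on an interval is an example. We write $\abs x$ for the maximum norm, $\Lambda_L=\set{1,\dots,L}^d$, and $\chi_I(K)$ for the spectral projection of an operator $K$. A box is a product of finite intervals of $\Z$.

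For $n=1$ the fine structure of the point spectrum is well understood. Simon \cite{S} proved that the eigenvalues are simple (see also \cite{KM}). Minami \cite{M}, after the work of Molchanov \cite{Mo} in one dimension, proved that the rescaled eigenvalues converge to a Poisson process in the region of localization. Combes, Germinet and Klein \cite{CGK} found a short proof of the estimate behind Minami's theorem. To bound a product of two eigenvalue counts, they expand one count as $\sum_x\scal{\delta_x,\chi_I(h_\Lambda)\delta_x}$, replace the other by a quantity that does not depend on $\omega_x$, and apply spectral averaging in $\omega_x$.

For $n\ge2$, localization at large disorder or weak interaction was established by Chulaevsky and Suhov \cite{ChS1} and by Aizenman and Warzel \cite{AW1}; see also \cite{KN1,KN2,FW}. Wegner estimates and the density of states are treated in \cite{Ki,KZ}. To our knowledge, the analogues of the theorems of Minami and Simon have remained open. Eigenvalues are known to have finite multiplicity in the region of localization \cite{KN1,KN2}, and we know of no limit theorem for the local statistics of the interacting model. Yet Poisson statistics is the usual numerical test of localization in interacting systems \cite{WP,OH}, and a level spacing bound is the hypothesis of Imbrie's work on many-body localization \cite{I}.

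The difficulty is that $\omega_x$ now multiplies $N_x$, the number of particles at $x$, which has rank of order $\abs\Lambda^{n-1}$. There are only $\abs\Lambda$ random variables for about $\abs\Lambda^n/n!$ eigenvalues. Even for $w=0$ one has to exclude relations such as $e_1+e_2=e_3+e_4$ between one-particle eigenvalues. The results for perturbations of higher rank \cite{NNS,HK,DE}, and the recent ones for Bernoulli potentials \cite{H} and band matrices \cite{FZ}, all concern a single particle.

Here we prove both analogues. Poisson statistics holds whenever the one-particle model is completely localized, so in particular for $d=1$ at every disorder. For fixed $n$ it holds at every energy where the density of states is positive. The interaction may be arbitrarily strong and of long range, as the Coulomb potential is. We do not use multi-particle localization. Simplicity of eigenvalues holds for every dimension, disorder and bounded interaction.

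The proof of Poisson statistics uses the idea of \cite{CGK} twice. In Lemma~\ref{lemgap} we free the second count from $\omega_x$ by giving $\omega_x$ the value that creates the first eigenvalue. In Lemma~\ref{lemW} the averaging variable is a constant added to the potential on a block of sites, and the second factor is an event about level differences, which does not depend on that constant. Averaging over such constants was used in \cite{ChS2,DE}. The reduction to independent blocks follows \cite{M,GK}, and the resulting limit theorem is of the type studied in \cite{SB}. For simplicity of eigenvalues we make the same constant complex. This turns eigenvalues inside dense point spectrum into isolated ones, and we return to the real axis by a boundary uniqueness theorem. Boundary uniqueness in the energy variable was applied to multiplicity in \cite{NNS}.

Section~\ref{secres} contains the main theorems, and Section~\ref{secapp} applies them to level spacings and to the XXZ chain. The theorems are proved in Sections~\ref{secP} and~\ref{secS}. Appendix~\ref{appW} supplies the spectral averaging estimates, and Appendix~\ref{appD} an approximation of the density of states.

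\section{Eigenvalue statistics and multiplicity}\label{secres}

We first recall the estimates of Wegner \cite{W} and Minami \cite{M}, in the form given in \cite{CGK}. For every finite $\Lambda$ and every interval $I$,
\begin{gather}
\E\tr\chi_I(h_\Lambda)\le\norm\rho_\infty\abs I\abs\Lambda,\label{wegner}\\
\E\set{\tr\chi_I(h_\Lambda)\,(\tr\chi_I(h_\Lambda)-1)}\le(\norm\rho_\infty\abs I\abs\Lambda)^2.\label{minami}
\end{gather}
Let $e_k$ and $\vphi_k$ be the eigenvalues, in increasing order, and the normalized eigenfunctions of $h_\Lambda$. The $e_k$ lie in a compact interval $J$ that does not depend on $\Lambda$. Covering $J$ by overlapping intervals of length $2\eps$, we get from \eqref{minami}
\begin{equation}\label{mingap}
\P\set{\abs{e_k-e_l}\le\eps\text{ for some }k\ne l}\le C\abs\Lambda^2\eps.
\end{equation}

The one-particle model is \emph{completely localized} if there are $C,\mu>0$ such that
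\begin{equation}\label{loc}
\E\sum_k\abs{\vphi_k(x)}\abs{\vphi_k(y)}\le C\e^{-\mu\abs{x-y}}\quad\text{for all boxes $\Lambda$ and $x,y\in\Lambda$}.
\end{equation}
This holds for every $\rho$ if $d=1$, and at large disorder in every dimension \cite{KS,A,AW2}.

Let $\nu\le\norm\rho_\infty$ be the one-particle density of states, that is, the density of the measure $\E\scal{\delta_0,\chi_\cdot(h_{\Z^d})\delta_0}$. The $n$-particle density of states is the $n$-fold convolution $\nu_n=\nu^{*n}$ (cf.\ \cite{KZ}), which is continuous for $n\ge2$. From now on $n$ and the energies may depend on $L$. We call $E$ \emph{admissible} if
\begin{equation}\label{adm}
\nu_n(E)\ge(n\log L)^{-1}.
\end{equation}
Since $\nu_n$ is supported in $nJ$, the other energies carry $\nu_n$-mass at most $\abs J/\log L$. Let $\lambda_1\le\lambda_2\le\dots$ be the eigenvalues of $H_{\Lambda_L}$. The mean level spacing and the rescaled point process at an admissible energy are
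\begin{equation}
\eta(E)=\frac1{D\,\nu_n(E)},\quad\text{where } D=\frac{L^{dn}}{n!},\qquad\text{and}\qquad
\xi_{L,E}=\sum_k\delta_{(\lambda_k-E)/\eta(E)}.
\end{equation}

\begin{theorem}\label{thmP}
For every $\gamma>0$ there is $\kappa=\kappa(d,\gamma)>0$ with the following property. Assume \eqref{loc} and, for large $L$, one of the conditions
\begin{itemize}
\item[(a)] $\sup_x(1+\abs x)^\gamma\abs{w(x)}<\infty$ and $2\le n\le\kappa\log L/\log\log L$;
\item[(b)] $\sup_x\e^{\abs x^\gamma}\abs{w(x)}<\infty$ and $2\le n\le L^\kappa$.
\end{itemize}
Fix $m\ge1$, and let $E_1,\dots,E_m$ be admissible energies with $\abs{E_i-E_j}/\eta(E_i)\to\infty$ for $i\ne j$. Then, as $L\to\infty$:
\begin{itemize}
\item[(i)] $\xi_{L,E_1},\dots,\xi_{L,E_m}$ converge jointly in law to independent Poisson processes on $\R$ of intensity one.
\item[(ii)] Fix $T>0$. With probability tending to one, every eigenvalue of $H_{\Lambda_L}$ within $T\eta(E_1)$ of $E_1$ is simple, and it has a unit eigenvector at distance $o(1)$ from a normalized (anti)symmetrized product of $n$ eigenfunctions of $h_{\Lambda_L}$.
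\end{itemize}
\end{theorem}

\begin{remark}
\begin{itemize}
\item[(i)] For fixed $n$, every $E$ with $\nu_n(E)>0$ is admissible for large $L$. If $\rho$ is uniform on an interval, then $\nu>0$ almost everywhere on the one-particle spectrum \cite{HM}, so the theorem covers the whole interior of the support of $\nu_n$.
\item[(ii)] In case (a) the interaction need not be small on the scale $\eta(E)$. For $w(x)=(1+\abs x)^{-1}$ and fixed $n$ it moves every eigenvalue by at least $1/L$, while the spacing is of order $L^{-dn}$.
\item[(iii)] We have not optimized $\kappa$. The theorem does not cover positive particle density, nor bands of bound states outside the support of $\nu_n$.
\end{itemize}
\end{remark}

The second theorem concerns infinite volume. It includes bound states, and it does not assume \eqref{loc}.

\begin{theorem}\label{thmS}
Let $d,n\ge1$ and let $w$ be bounded. With probability one, every eigenvalue of $H_{\Z^d}$ on $\cH_n(\Z^d)$ is simple.
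\end{theorem}

\begin{remark}
The proof uses only that the $\omega_x$ are independent and uniformly bounded, with absolutely continuous laws. The interaction may be any bounded real symmetric function of $(x_1,\dots,x_n)$.
\end{remark}

\section{Applications to level spacings and spin chains}\label{secapp}

\subsection{Level spacings and the gap ratio}

Numerical work usually averages over the spectrum of a sample. A common statistic, introduced by Oganesyan and Huse \cite{OH}, is the gap ratio
\[
q_k=\frac{\min\set{\lambda_{k+1}-\lambda_k,\lambda_{k+2}-\lambda_{k+1}}}{\max\set{\lambda_{k+1}-\lambda_k,\lambda_{k+2}-\lambda_{k+1}}}\qquad(0/0:=0).
\]
Let $D'=\dim\cH_n(\Lambda_L)-2$, and for $k\le D'$ define the pair of unfolded gaps
\[
s_k=D\,\nu_n(\lambda_k)\,(\lambda_{k+1}-\lambda_k,\ \lambda_{k+2}-\lambda_{k+1})\in[0,\infty)^2.
\]
One-particle results on empirical spacings are in \cite{GK}.

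\begin{theorem}\label{thmgap}
Under the hypotheses of Theorem~\ref{thmP} on the model and on $n$, the measure $\frac1{D'}\sum_k\delta_{s_k}$ converges weakly, in probability, to $\e^{-s-t}\,\d s\,\d t$. Moreover,
\[
\frac1{D'}\sum_kq_k\longrightarrow2\log2-1\quad\text{in probability}.
\]
\end{theorem}

\begin{proof}
Let $f\ge0$ be continuous with compact support in $(0,\infty)^2$, and let $\bar f$ be its integral against $\e^{-s-t}\,\d s\,\d t$. For $E$ in the set $\mathcal E$ of admissible energies put
\[
G(E)=\sum_k\chi_{[0,1]}\Big(\frac{\lambda_k-E}{\eta(E)}\Big)\,f\Big(\frac{\lambda_{k+1}-\lambda_k}{\eta(E)},\frac{\lambda_{k+2}-\lambda_{k+1}}{\eta(E)}\Big).
\]
This is a functional of $\xi_{L,E}$. Under the Poisson law it is almost surely continuous and has mean $\bar f$. Let $G_K=\min\set{G,K}$, whose Poisson mean $c_K$ increases to $\bar f$ as $K\to\infty$.

Theorem~\ref{thmP} applies to arbitrary sequences of energies, and $\eta\le1/L$ on $\mathcal E$ by \eqref{scales} below. Hence $\E G_K(E)\to c_K$ and $\E\set{G_K(E)G_K(E')}\to c_K^2$, uniformly over $E,E'\in\mathcal E$ with $\abs{E-E'}\ge L^{-1/2}$. Such pairs have $\nu_n\otimes\nu_n$-mass $1-o(1)$. Therefore
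\begin{equation}\label{lln}
\int_{\mathcal E}G_K(E)\,\nu_n(E)\,\d E\longrightarrow c_K\quad\text{in probability}.
\end{equation}
If $E\in\mathcal E$ and $0\le\lambda_k-E\le\eta(E)$, then $\nu_n(E)=(1+o(1))\nu_n(\lambda_k)$ uniformly, by Lemma~\ref{lemmean} below. So for each $k$ these energies have $\nu_n$-mass at most $(1+o(1))/D$, and on them the $k$-th term of $G$ is $f(s_k)+o(1)$. Since $D'/D\to1$, the left side of \eqref{lln} is at most $\frac1{D'}\sum_kf(s_k)+o(1)$.

Thus $\frac1{D'}\sum_kf(s_k)\ge\bar f-\eps$ with probability tending to one, for every $f$ as above and every $\eps>0$. All the measures involved have mass one, so weak convergence follows. Finally, the ratio of the smaller to the larger of two independent standard exponential variables has density $2(1+q)^{-2}$ on $[0,1]$, and mean $2\log2-1$.
\end{proof}

\subsection{The XXZ chain in a random field}

Let $\sigma_x^\pm$ be the spin raising and lowering operators and $N_x=\frac12(1-\sigma^z_x)$. For $U\in\R$ consider
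\begin{equation}\label{xxz}
\sum_{x=1}^{L-1}\big(-\sigma_x^+\sigma_{x+1}^--\sigma_x^-\sigma_{x+1}^++UN_xN_{x+1}\big)+\sum_{x=1}^L\omega_xN_x .
\end{equation}
Listing the down spins in increasing order identifies the subspace $\sum_xN_x=n$ with the fermionic space $\cH_n(\Lambda_L)$ for $d=1$. The operator \eqref{xxz} becomes \eqref{defH} with $w=U\chi_{\set{-1,1}}$, and we obtain the following.

\begin{corollary}
For every $U$ and $\rho$, the conclusions of Theorems~\ref{thmP} and~\ref{thmgap} hold for \eqref{xxz} with $n$ down spins, $2\le n\le L^{\kappa(1,1)}$. On the infinite chain, almost surely, the restriction to any fixed finite number of down spins has only simple eigenvalues.
\end{corollary}

\section{Proof of Poisson statistics}\label{secP}

Constants $C$ in this section do not depend on $L$, $n$ or the energies. We set $\theta=1/(4d+6)$.

\subsection{Differences of one-particle eigenvalues}

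If a fixed number $c$ occurred with positive probability as a difference $e_k-e_l$, two distant particles could exchange the energy $c$, and the two-particle spectrum would be degenerate. We therefore need \eqref{mingap} for all differences. Klopp's decorrelation estimates \cite{Kl} are of this nature, but for $d\ge2$ they require $\abs c$ to be large. The following bound is enough for us.

\begin{lemma}\label{lemgap}
For every box $\Lambda$, every $c\in\R$ and every $\eps>0$,
\[
\P\set{\abs{e_k-e_l-c}\le\eps\text{ for some }k\ne l}\le C\abs\Lambda^2\eps^\theta .
\]
\end{lemma}

\begin{proof}
Put $M=\eps^{-\theta}$. We may assume $M\ge2$ and $\abs c\le\abs J+1$. If $\abs c\le1/M$ the claim follows from \eqref{mingap}, so let $\abs c>1/M$. The indicator of the event is at most
\begin{equation}\label{expand}
\sum_{x\in\Lambda}\sum_k\abs{\vphi_k(x)}^2\chi_J(e_k)\,\mathbf 1\set{\dist(e_k-c,\sigma(h_\Lambda))\le\eps}.
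\end{equation}

Fix $x$. Let $S$ be the set of its neighbors in $\Lambda$, and put $h'=h_{\Lambda\setminus\set x}$ and $h''=h_{\Lambda\setminus(S\cup\set x)}$. Write $h[t]$ for $h_\Lambda$ with $\omega_x$ replaced by $t$. By the Schur complement formula,
\[
\scal{\delta_x,(h[t]-z)^{-1}\delta_x}=\frac1{t-\tau(z)},\qquad\tau(z)=z+\scal{\chi_S,(h'-z)^{-1}\chi_S}.
\]
So the spectral measure of $\delta_x$ has mass $1/\tau'(E)$ at each solution of $\tau(E)=t$. We integrate in $t=\omega_x$ and substitute $t=\tau(E)$. The expectation of the term $x$ in \eqref{expand} is then at most
\begin{equation}\label{averaged}
\norm\rho_\infty\int_J\P\set{\dist\big(E-c,\sigma(h[\tau(E)])\big)\le\eps}\d E .
\end{equation}

Fix $E\in J$ and let $E'=E-c$. By \eqref{wegner}, outside an event of probability $C\abs\Lambda/M$, both $E$ and $E'$ are at distance at least $1/M$ from $\sigma(h')\cup\sigma(h'')$. Assume this, and let $\lambda$ be an eigenvalue of $h[\tau(E)]$ with $\abs{\lambda-E'}\le\eps\le1/(2M)$. Then $\tau(\lambda)=\tau(E)$, and $\tau'\le CM^2$ between $\lambda$ and $E'$. Hence
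\begin{equation}\label{taudiff}
\abs{\tau(E)-\tau(E')}\le C\eps M^2 .
\end{equation}

For $y\in\set{E,E'}$, the $S\times S$ block of $(h'-y)^{-1}$ is $(\diag(\omega_S)-\Gamma_y)^{-1}$, where $\Gamma_y$ depends only on $y$ and $h''$, and $\norm{\Gamma_y}\le CM$. Let $p_y=\det(\diag(\omega_S)-\Gamma_y)$, so that $\abs{p_y}\le CM^{2d}$. By Cramer's rule,
\[
R=p_E\,p_{E'}\,(\tau(E)-\tau(E'))
\]
is a polynomial in $\omega_S$ of degree at most two in each variable, and the coefficient of $\prod_{u\in S}\omega_u^2$ is $E-E'=c$. By \eqref{taudiff}, $\abs R\le C\eps M^{4d+2}=CM^{-4}$.

The integral $\int\abs{(t-z_1)(t-z_2)}^{-1/3}\rho(t)\,\d t$ is bounded uniformly in $z_1,z_2\in\C$. Integrating one variable at a time, and passing each time to the leading coefficient, we get $\E_{\omega_S}\abs R^{-1/3}\le C\abs c^{-1/3}\le CM^{1/3}$. So, given $h''$, the event $\abs R\le CM^{-4}$ has probability at most $C/M$. Thus \eqref{averaged} is at most $C\abs\Lambda/M$, and we sum over $x$.
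\end{proof}

\subsection{Blocks and sectors}

We take $\kappa=\theta\min\set{1,\gamma}/(400d)$ and
\[
r=\lceil n(\log L)^2\rceil,\qquad\ell=r^5,\qquad v=\ell^d,\qquad g=v^{-4n/\theta}.
\]
For large $L$ and admissible $E$ we have
\begin{equation}\label{scales}
\ell\le\sqrt L,\qquad\eta(E)\le\frac rD\le L^{-n/2}\le g^2,\qquad n^2\sup_{\abs x>\sqrt L}\abs{w(x)}\le g^2 .
\end{equation}
Indeed, $r\le L^{2\kappa}$, so $\log g^{-2}=40d\,\theta^{-1}n\log r\le\frac n5\log L$. Together with $D\ge(L/n)^n$ this gives the first two statements, and also the third in case (b), because $\kappa<\gamma/2$. In case (a) we have $r\le(\log L)^3$, so $g^2\ge L^{-3\gamma/10}$, and the third statement follows again.

Place $M_L=\lfloor L/\ell\rfloor^d$ disjoint cubes of side $\ell$, called \emph{blocks}, in a grid inside $\Lambda_L$. A \emph{sector} is a set $\bB=\set{B_1,\dots,B_n}$ of blocks at mutual distances greater than $\sqrt L$, listed in a fixed order. Let $\cB$ be the set of sectors. On $\ell^2(B_1\times\dots\times B_n)$ define
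\[
H^0_\bB=\sum_jh_{B_j}^{(j)},\qquad H_\bB=H_\bB^0+W_\bB,\qquad W_\bB=\sum_{i<j}w(x_i-x_j).
\]
By \eqref{scales}, $\norm{W_\bB}\le g^2$. The eigenvalues and eigenvectors of $H^0_\bB$ are sums $\lambda^0_a$ and tensor products $\Phi_a$ of those of the $h_{B_j}$, indexed by $a\in\set{1,\dots,v}^n$.

The space $\cH_n(\Lambda_L)$ has the occupation number basis $\delta_\bx$. It is indexed by \emph{configurations} $\bx$, which are sets (for bosons, multisets) of $n$ sites. Normalized (anti)symmetrization maps the spaces $\ell^2(B_1\times\dots\times B_n)$ isometrically onto mutually orthogonal subspaces of $\cH_n(\Lambda_L)$, taking basis vectors to basis vectors up to sign. We identify these spaces with their images. The \emph{depth} of $\bx\in B_1\times\dots\times B_n$ is $\min_j\dist(x_j,\Z^d\setminus B_j)$. A configuration is \emph{deep} if it lies in some sector and has depth greater than $7r^2$.

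The fraction of blocks within distance $\sqrt L$ of a given one is at most $CL^{-d/2}\le Cr^{-5}$. Also $M_Lv\ge(L-\ell)^d$ and $n\le r$. Hence
\begin{equation}\label{count}
\abs\cB v^n=D\,(1+O(r^{-3})),\qquad\#\set{\bx\text{ not deep}}\le CDr^{-2}.
\end{equation}
For the second bound, note that there are at most $(L^d+n)^n/n!$ configurations, of which $\abs\cB(\ell-14r^2)^{dn}$ are deep.

Fix finite unions of bounded intervals $I_1,\dots,I_m$, on which constants may now depend, and put
\[
\cI=\bigcup_{j=1}^m\big(E_j+\eta(E_j)I_j\big).
\]
For large $L$ the union is disjoint, and $\abs\cI\le Cr/D$. Call a sector \emph{generic} if
\begin{equation}\label{generic}
\abs{\lambda_a^0-\lambda_{a'}^0-(E_i-E_j)}>g\quad\text{for all $a\ne a'$ and all $i,j\le m$, including $i=j$}.
\end{equation}
To estimate the probability of failure, choose a block in which $a$ and $a'$ differ, fix the indices and the potential in the other blocks, and apply Lemma~\ref{lemgap}. This gives
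\begin{equation}\label{nongeneric}
\P\set{\bB\text{ is not generic}}\le Cn\,v^{2n}g^\theta=Cn\,v^{-2n}\le Cv^{-4}.
\end{equation}

A configuration is \emph{good} if it is deep and its sector is generic. Let $X$ be the random projection onto the span of the $\delta_\bx$ with $\bx$ not good. The event \eqref{generic} is unchanged when a constant is added to the potential on $B_1$. So we may use Lemma~\ref{lemW}(ii) and \eqref{nongeneric} for deep configurations, and Lemma~\ref{lemW}(i) and \eqref{count} for the others. We obtain
\begin{equation}\label{badtrace}
\E\tr X\chi_\cI(H_{\Lambda_L})+\sum_{\bB\in\cB}\E\tr X\chi_\cI(H_\bB)\le CD\,(v^{-3/2}+r^{-2})\abs\cI\le\frac Cr .
\end{equation}

\subsection{The eigenvalues of the sectors}

Since $W_\bB$ may be much larger than the level spacing, we need some regularity to compute the mean number of eigenvalues in $\cI$.

\begin{lemma}\label{lemmean}
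The measure $v^{-n}\,\E\tr\chi_\cdot(H_\bB)$ has a continuous density $\nu_\bB$. If $E$ is admissible and $\abs{E'-E}\le g$, then both $\nu_\bB(E')$ and $\nu_n(E')$ equal $\nu_n(E)(1+O(r^{-3}))$.
\end{lemma}

\begin{proof}
Let $Y$ be the $k$-th eigenvalue of $H_\bB$ or of $H^0_\bB$. Adding $s$ to the potential on $B_1$ and $t$ on $B_2$ changes $Y$ into $Y+s+t$. By independence of the two blocks and \eqref{shift}, for $f\in C_c^\infty(\R)$,
\[
\abs{\E\set{f(Y+s+t)-f(Y+s)-f(Y+t)+f(Y)}}\le K\abs{st}\norm f_\infty,
\]
where $K=(v\norm\rho_{BV})^2$. Thus $\abs{\E f''(Y)}\le K\norm f_\infty$. The law of $Y$ has compact support, and its second derivative is a measure of total variation at most $K$. So it has a $K$-Lipschitz density, which is bounded by $\sqrt K$ because its integral is one.

The $k$-th eigenvalues of $H_\bB$ and $H_\bB^0$ differ by at most $g^2$, so their distribution functions differ by at most $\sqrt Kg^2$. Comparing difference quotients with step $g$, we see that their densities differ by at most $2Kg+2\sqrt Kg\le Cv^2g$.

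Now average over $k$. For $H_\bB^0$ the average density is $\tilde\nu_\ell^{*n}$, where $\tilde\nu_\ell$ is the density of $v^{-1}\E\tr\chi_\cdot(h_{\Lambda_\ell})$. Hence $\tilde\nu_\ell^{*n}$ is $K$-Lipschitz and lies within $Cv^2g$ of $\nu_\bB$. By Lemma~\ref{lemdos} it also lies within $Cn/\ell$ of $\nu_n$. It remains to note that $v^2g+n/\ell\le Cr^{-4}$ and $\nu_n(E)\ge1/r$.
\end{proof}

\begin{lemma}\label{lemsectors}
Theorem~\ref{thmP}(i) holds with $H_{\Lambda_L}$ replaced by $\bigoplus_{\bB\in\cB}H_\bB$.
\end{lemma}

\begin{proof}
Let $Y_\bB=\tr\chi_\cI(H_\bB)$. By Lemma~\ref{lemmean} and \eqref{count},
\begin{equation}\label{mean}
\sum_\bB\E Y_\bB\longrightarrow\abs{I_1}+\dots+\abs{I_m}.
\end{equation}
Put $Z_\bB=Y_\bB$ if $\bB$ is generic, and $Z_\bB=0$ otherwise. By \eqref{badtrace}, $\sum_\bB\E(Y_\bB-Z_\bB)\le C/r$. Two eigenvalues of $H_\bB$ in $\cI$ would make the left side of \eqref{generic} at most $Cg^2$ for some $a\ne a'$ and $i,j$. Hence $Z_\bB\in\set{0,1}$.

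The variable $Z_\bB$ is independent of the family of all $Z_{\bB'}$ with $\bB'\cap\bB=\emptyset$. By the Chen--Stein bound \cite[Theorem~1]{AGG}, the total variation distance between the law of $\sum_\bB Z_\bB$ and the Poisson law with the same mean is at most
\begin{equation}\label{stein}
2\sum_{\bB\cap\bB'\ne\emptyset}\E Z_\bB\,\E Z_{\bB'}+2\sum_{\bB\cap\bB'\ne\emptyset,\ \bB\ne\bB'}\E\set{Z_\bB Z_{\bB'}}.
\end{equation}
By Lemma~\ref{lemW}(i), the expectation of $Y_\bB$ over the potential in any one of its blocks is at most $p=\norm\rho_\infty v^n\abs\cI$. If $\bB\ne\bB'$, we integrate first over a block of $\bB'$ that is not in $\bB$, and get $\E\set{Z_\bB Z_{\bB'}}\le p^2$. A sector shares a block with at most $nM_L^{n-1}/(n-1)!\le Cn^2\abs\cB/M_L$ sectors. Since $\abs\cB p\le Cr$ and $M_L\ge\ell=r^5$, the quantity \eqref{stein} is at most $Cr^2n^2/M_L\le C/r$.

So both the mean of $\sum_\bB Y_\bB$ and the probability that it vanishes converge to their Poisson values, for all choices of $I_1,\dots,I_m$. These two conditions imply convergence in law to a simple point process, by Kallenberg's criterion \cite[Proposition~16.17]{Ka}, which we apply on the disjoint union of $m$ lines.
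\end{proof}

\subsection{Comparison with the full Hamiltonian}

Call a quantity \emph{negligible} if it is $O(L^{-pn})$ for every fixed $p$. Thus $\e^{-cr}$ is negligible for every $c>0$. The numbers $\dim\cH_n(\Lambda_L)$, $n!$, $1/\eta(E_j)$ and $1/g$ are $O(L^{dn})$, so multiplication by them preserves negligibility.

For each eigenfunction of a block choose a \emph{center}, a site where its modulus is largest, and hence at least $v^{-1/2}$. By \eqref{loc} and Markov's inequality, there is an event $\Omega_L$ of probability at least $1-CL^{2d}\e^{-\mu r/2}$ on which every eigenfunction of every block is bounded by $v^{1/2}\e^{-\mu r/2}$ at distance $r$ or more from its center. Let $\bx_a$ be the $n$-tuple of centers of the factors of $\Phi_a$.

\begin{lemma}\label{lempert}
Suppose that $\Omega_L$ occurs and $\bB$ is generic. Then $H_\bB$ has an orthonormal basis of eigenvectors $\Psi_a$ such that $\norm{\Psi_a-\Phi_a}\le Cg$, and $\Psi_a(\by)$ is negligible for $\abs{\by-\bx_a}\ge3r^2$.
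\end{lemma}

\begin{proof}
The $\lambda_a^0$ are more than $g$ apart, so $H_\bB$ has exactly one eigenvalue $\lambda_a$ within $g^2$ of each. Let $\Psi_a$ be a corresponding unit eigenvector, and
\[
R_a=\sum_{a'\ne a}(\lambda^0_{a'}-\lambda_a)^{-1}\scal{\Phi_{a'},\cdot\,}\Phi_{a'} .
\]
Then $\norm{R_a}\le2/g$, and the eigenvalue equation gives $(1+R_aW_\bB)\Psi_a=\scal{\Phi_a,\Psi_a}\Phi_a$. As $\norm{R_aW_\bB}\le2g$, the first claim follows after a choice of phase.

Since $W_\bB$ is a multiplication operator, $\scal{\Phi_{a'},W_\bB\Phi_{a''}}$ is negligible whenever $\abs{\bx_{a'}-\bx_{a''}}\ge2r$. Let $\widetilde W$ be obtained by deleting these matrix elements. Up to a negligible error, $\Psi_a$ is a multiple of $\sum_{k=0}^r(-R_a\widetilde W)^k\Phi_a$. This vector is a combination of those $\Phi_{a'}$ with $\abs{\bx_{a'}-\bx_a}\le2r^2$, and each of them is negligible at $\by$.
\end{proof}

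\begin{proof}[Proof of Theorem~\ref{thmP}]
We work on $\Omega_L$. Call $\Psi_a$ \emph{interior} if its sector is generic and $\bx_a$ has depth greater than $4r^2$. The interior vectors of all sectors form an orthonormal family. Let $P$ project onto their span, and put $P^\perp=1-P$.

On a sector, $H_{\Lambda_L}$ differs from $H_\bB$ only by hopping out of configurations of depth one. By Lemma~\ref{lempert}, $(H_{\Lambda_L}-\lambda_a)\Psi_a$ is therefore negligible for interior $\Psi_a$. It follows that
\begin{equation}\label{Hprime}
H'=\sum_{\Psi_a\text{ interior}}\lambda_a\scal{\Psi_a,\cdot\,}\Psi_a+P^\perp H_{\Lambda_L}P^\perp
\end{equation}
differs from $H_{\Lambda_L}$ by an operator of negligible norm. The same lemma shows that a vector $\Psi_a$ of a generic sector that is not interior is negligible on deep configurations. Expanding $\delta_\by$, for good $\by$, in the eigenvectors of its sector, we find that
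\begin{equation}\label{complete}
\norm{(1-X)P^\perp}\quad\text{is negligible}.
\end{equation}

Fix $T>0$. Let $\cI_T$ be the set $\cI$ with all $I_j=[-T,T]$, and use \eqref{badtrace} for $\cI_{T+1}$. Every eigenvalue of $\bigoplus H_\bB$ in $\cI_T$ that does not come from an interior vector contributes at least $\frac12$ to $\sum_\bB\tr X\chi_{\cI_{T+1}}(H_\bB)$. Next, let $u\in\Ran P^\perp$ be a unit eigenvector of $H'$ with eigenvalue in $\cI_T$. Then $u-\chi_{\cI_{T+1}}(H_{\Lambda_L})u$ is negligible, and so is $u-Xu$, by \eqref{complete}. Hence
\[
\tr X\chi_{\cI_{T+1}}(H_{\Lambda_L})\ge\norm{\chi_{\cI_{T+1}}(H_{\Lambda_L})Xu}^2\ge\tfrac12 .
\]
By \eqref{badtrace}, with probability $1-o(1)$ neither kind of eigenvalue exists. In that case $H'$ and $\bigoplus H_\bB$ have the same eigenvalues in $\cI_T$, with multiplicity. The ordered eigenvalues of $H'$ and $H_{\Lambda_L}$ differ by $o(\min_j\eta(E_j))$. Since $T$ is arbitrary, (i) follows from Lemma~\ref{lemsectors}.

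For (ii), apply the above with $T+2$ in place of $T$. The limit process is simple, so with probability $1-o(1)$ the eigenvalues of $H'$ within $(T+2)\eta(E_1)$ of $E_1$ are simple and at least $\eta(E_1)/\log L$ apart. Then the eigenvalues of $H_{\Lambda_L}$ in question are simple, and each has an eigenvector at negligible distance from an interior $\Psi_a$, hence within $Cg$ of $\Phi_a$. Each factor of $\Phi_a$ solves the eigenvalue equation of $h_{\Lambda_L}$ up to a negligible error. By \eqref{mingap}, all gaps of $h_{\Lambda_L}$ exceed $L^{-3d}$ with probability $1-o(1)$. So each factor is at negligible distance from an eigenfunction of $h_{\Lambda_L}$.
\end{proof}

\section{Proof of simplicity of eigenvalues}\label{secS}

In this section $n$ is fixed, and $H_\omega$ denotes $H_{\Z^d}$ for an arbitrary bounded real sequence $\omega$. Fix a box $\Lambda$ with at least $n$ sites. Let $N=\sum_{x\in\Lambda}N_x$, and let $\Pi$ project onto the configurations with all particles in $\Lambda$. Although $N$ has infinite rank for $n\ge2$,
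\[
N=N'+\Pi,\qquad N'\le n-1,\qquad\operatorname{rank}\Pi<\infty .
\]
For $\Im s>0$ let $U_s=\set{z:\Im z>(n-1)\Im s}$. Taking imaginary parts gives
\begin{equation}\label{dissip}
\norm{(H_\omega+sN'-z)^{-1}}\le\big(\Im z-(n-1)\Im s\big)^{-1}\quad\text{for }z\in U_s .
\end{equation}
By the Weinstein--Aronszajn formula \cite[Section~IV.6]{Kat}, the spectrum of $H_\omega+sN$ in $U_s$ consists of isolated eigenvalues. With their algebraic multiplicities, they are the zeros of
\begin{equation}
F(\omega,z)=\det\big(1+s\,\Pi(H_\omega+sN'-z)^{-1}\Pi\big),
\end{equation}
a function that tends to $1$ as $\Im z\to\infty$.

We will use the following fact twice. Let $A$ be bounded, $B$ bounded and self-adjoint, and $P$ the projection onto $\ker B$. Suppose that $PAP$ is invertible on $\Ran P$. If $\abs{t_k}\to\infty$ and the operators $(A+t_kB)^{-1}$ are uniformly bounded, then
\begin{equation}\label{weak}
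(A+t_kB)^{-1}\longrightarrow(PAP)^{-1}P\quad\text{weakly}.
\end{equation}
Indeed, any weak limit point $u$ of $(A+t_kB)^{-1}f$ satisfies $Bu=0$ and $PAu=Pf$.

\subsection{Complex coupling}

\begin{lemma}\label{lemcomplex}
Fix $s$ with $\Im s>0$. With probability one, all eigenvalues of $H_\omega+sN$ in $U_s$ are algebraically simple.
\end{lemma}

\begin{proof}
For $Q_R=[-R,R]^d\cap\Z^d\supset\Lambda$, define $F_R$ like $F$, with $H_{Q_R}$ in place of $H_\omega$. Then
\begin{equation}\label{CT}
\abs{F(\omega,z)-F_R(\omega,z)}\le C\e^{-cR},
\end{equation}
uniformly in all bounded real $\omega$ and in $z$ in a compact subset of $U_s$. This is the Combes--Thomas argument. Conjugation by $\exp(c\max_j\abs{x_j})$ changes only the hopping terms, by $O(c)$ in norm. By the finite volume version of \eqref{dissip}, for small $c$ the operator $(H_{Q_R}+sN'-z)^{-1}\Pi$ is thus $O(\e^{-cR})$ on configurations touching the boundary of $Q_R$. The resolvent identity and \eqref{dissip} now give \eqref{CT}.

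Suppose that $F(\omega^0,\cdot)$ has a multiple zero. Choose a rational disc $\mathbb D$ containing it, with closure in $U_s$ and no zero on its boundary. By \eqref{CT} and Rouch\'e's theorem, there are $R$, $k\ge2$, and an open rational box $O\subset\R^{Q_R}$ containing $\omega^0|_{Q_R}$, with the following property. For every bounded $\omega$ with $\omega|_{Q_R}\in O$, both $F(\omega,\cdot)$ and $F_R(\omega,\cdot)$ have $k$ zeros in $\mathbb D$ and none on its boundary. No restriction is placed on the size of $\omega$ outside $Q_R$.

For such $\omega$ let $\Disc(\omega)=\prod_{i<j}(z_i-z_j)^2$, where the $z_i$ are the zeros of $F(\omega,\cdot)$ in $\mathbb D$. There are countably many triples $(\mathbb D,R,O)$, so it suffices to show that
\[
\P\set{\omega|_{Q_R}\in O,\ \Disc(\omega)=0}=0 .
\]
Suppose not, and let $S=Q_{R+1}\setminus Q_R$. By Fubini's theorem we can fix $\omega$ outside $Q_{R+1}$ so that $\Disc$ vanishes on a subset of $O\times\R^S$ of positive Lebesgue measure. The power sums of the $z_i$ are contour integrals, so $\Disc$ is real analytic on this connected set. Hence it vanishes there identically.

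Set $\omega_x=t$ for all $x\in S$, let $t\to\infty$, and apply \eqref{weak} with $B=\sum_{x\in S}N_x$. The subspace $\cH_n(Q_R)$ reduces the compression of $H_\omega+sN'$ to $\ker B$, because no particle can cross $S$. Thus $F\to F_R$ locally uniformly in $z$. It follows that the matrix $H_{Q_R}+sN$ has a multiple eigenvalue for all $\omega\in O$.

The discriminant of its characteristic polynomial is a polynomial in $\omega$, and so it must be zero. But its homogeneous part of top degree is the discriminant of the diagonal matrix $\sum_x\omega_xN_x$. This is not zero, since distinct configurations have distinct occupation numbers. (A similar finite volume argument appears in \cite{AS}.) This contradiction proves the lemma.
\end{proof}

\subsection{Return to real coupling}

Call $\omega$ \emph{degenerate} if there are $E\in\R$ and a contraction $V\colon\C^2\to\cH_n(\Z^d)$ such that
\begin{equation}\label{degen}
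H_\omega V=EV\quad\text{and}\quad V^*\Pi V\ge1-\tfrac1{2n}.
\end{equation}
By weak compactness of the contractions, and because $\Pi$ has finite rank, the degenerate sequences form a closed subset of $[-K,K]^{\Z^d}$ for every $K$. Let $\Gamma_\eps=\set{s:\abs{\Re s}<\Im s<\eps}$.

\begin{lemma}\label{lemcone}
Let $\omega$ be degenerate. There are rational numbers $\alpha\in(n-1,n-\frac12)$ and $\eps>0$ such that:
\begin{itemize}
\item[(i)] for $s\in\Gamma_\eps$, the operator $H_\omega+sN$ has no spectrum on the line $\Im z=\alpha\Im s$;
\item[(ii)] as $s\to0$ in $\Gamma_\eps$, at least two of its eigenvalues above that line, counted with algebraic multiplicity, tend to the number $E$ of \eqref{degen}.
\end{itemize}
\end{lemma}

\begin{proof}
Let $P_\lambda$ project onto $\ker(H_\omega-\lambda)$. The eigenvalues of all the operators $P_\lambda NP_\lambda$ form a countable set. Only finitely many exceed $n-\frac34$, since the corresponding orthonormal eigenvectors satisfy $\norm{\Pi\psi}^2\ge\frac14$. So we can choose a rational $\alpha\in(n-\frac34,n-\frac12)$ that is not one of these eigenvalues.

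Suppose that (i) fails for every $\eps$. Then there are $s_k\to0$ in $\Gamma_1$ and unit vectors $\psi_k$ with $(H_\omega+s_kN)\psi_k=z_k\psi_k$ and $\Im z_k=\alpha\Im s_k$. Taking imaginary parts gives $\scal{\psi_k,N\psi_k}=\alpha$, so $\norm{\Pi\psi_k}^2\ge\frac14$. Along a subsequence, $z_k\to\lambda\in\R$ and $\psi_k\to\psi\ne0$ weakly, with $H_\omega\psi=\lambda\psi$. Write $z_k=\lambda+s_k\zeta_k$. Then
\[
P_\lambda N\psi_k=\zeta_kP_\lambda\psi_k .
\]
Pairing with $\psi$ shows that $\zeta_k$ converges to the real number $u=\scal{\psi,N\psi}/\norm\psi^2$. Hence $P_\lambda N\psi=u\psi$. But $\abs{\Re s_k}<\Im s_k$, so $\alpha=\Im(s_k\zeta_k)/\Im s_k\to u$. This contradicts the choice of $\alpha$.

For (ii), put $P=P_E$ and $z=E+s\zeta$, with $\zeta$ in the sector $\abs{\Im\zeta}<\Re\zeta-(n-1)$. For $s\in\Gamma_1$,
\[
\Im z-(n-1)\Im s\ge\big(\Re\zeta-(n-1)-\abs{\Im\zeta}\big)\Im s .
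\]
By \eqref{dissip}, the operators
\[
s(H_\omega+sN'-z)^{-1}=\big(N'-\zeta+s^{-1}(H_\omega-E)\big)^{-1}
\]
are therefore bounded uniformly in $s\in\Gamma_1$, locally uniformly in $\zeta$. By \eqref{weak}, as $s\to0$ in $\Gamma_1$,
\[
F(\omega,E+s\zeta)\longrightarrow\det\big(1+\Pi P(PN'P-\zeta)^{-1}P\Pi\big)
\]
locally uniformly in the sector. The zeros of the limit are the eigenvalues of $PNP$ greater than $n-1$, with their multiplicities. Since $N\ge n\Pi$, \eqref{degen} gives $\scal{\psi,N\psi}\ge(n-\frac12)\norm\psi^2$ on the two-dimensional space $\Ran V\subset\Ran P$. So the limit has at least two zeros in $[n-\frac12,n]$. By Hurwitz's theorem they attract at least two zeros $\zeta(s)$ of $F(\omega,E+s\,\cdot)$. The eigenvalues $E+s\zeta(s)$ tend to $E$, and for small $s$ they lie above the line, because $\alpha<n-\frac12$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmS}]
For almost every $\omega$, the conclusion of Lemma~\ref{lemcomplex} holds for all $s$ in the upper half-plane with rational coordinates. Fix such an $\omega$. We claim that the closed set
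\[
\mathcal T=\set{t\in\R:\ \omega+t\chi_\Lambda\text{ is degenerate}}
\]
has Lebesgue measure zero.

Suppose not. Note that $H_{\omega+t\chi_\Lambda}=H_\omega+tN$. For given $\alpha$ and $\eps$, the set of $t\in\mathcal T$ for which Lemma~\ref{lemcone}(i) holds is closed, because $\Gamma_\eps$ is open. The proof of (ii) applies to every $\alpha\in(n-1,n-\frac12)$. So there are $\alpha$, $\eps$ and a compact set $\mathcal T'\subset\mathcal T$, of positive measure and diameter less than $\eps$, on which both (i) and (ii) hold. The set
\[
\mathcal D=\bigcup_{t\in\mathcal T'}(t+\Gamma_\eps)=\set{x+iy:\ \dist(x,\mathcal T')<y<\eps}
\]
is a Jordan domain with rectifiable boundary. For $s\in\mathcal D$, the line $\Im z=\alpha\Im s$ misses the spectrum of $H_\omega+sN$. The Riesz projection for the spectrum above it is therefore analytic in $s$, with constant finite rank. Let $f(s)$ be the discriminant of the corresponding eigenvalues. It is bounded and analytic on $\mathcal D$, and nonzero at points with rational coordinates.

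By (ii), $f(t+iy)\to0$ as $y\downarrow0$, for every $t\in\mathcal T'$. We now follow the proof of the Lusin--Privalov theorem (see \cite{Ko}). Map $\mathcal D$ conformally onto the unit disc. By the theorem of F.~and M.~Riesz, $\mathcal T'$ goes to a set of positive length. By Lindel\"of's theorem, the transported function has radial limit zero on that set. Being bounded, it vanishes identically. This contradiction proves the claim.

By Fubini's theorem, $\P\set{\omega+t\chi_\Lambda\text{ is degenerate}}=0$ for almost every $t$. As $t\to0$, the law of $\omega+t\chi_\Lambda$ converges to that of $\omega$ in total variation. Hence $\omega$ is almost surely not degenerate, simultaneously for all boxes $\Lambda$. Finally, $\Pi\to1$ strongly as $\Lambda\uparrow\Z^d$, so a multiple eigenvalue of $H_\omega$ would make $\omega$ degenerate for some box.
\end{proof}

\appendix

\section{Spectral averaging for several particles}\label{appW}

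The first lemma is standard \cite{CH}. We include the short proof.

\begin{lemma}\label{lemsa}
Let $K$ and $N\ge0$ be Hermitian matrices, and let $\psi$ be a unit vector with $N\psi=k\psi$, $k\ge1$. Then $\int_\R\scal{\psi,\chi_I(K+tN)\psi}\d t\le\abs I$ for every interval $I$.
\end{lemma}

\begin{proof}
For $\Im z>0$, the operator $A=N^{1/2}(K-z)^{-1}N^{1/2}$ on $\Ran N$ has positive definite imaginary part. The resolvent identity gives
\[
k\scal{\psi,(K+tN-z)^{-1}\psi}=\scal{\psi,(t+A^{-1})^{-1}\psi}.
\]
The right side is a rational function of $t$. Its poles lie in the upper half-plane, and it equals $t^{-1}+O(t^{-2})$ at infinity. So its imaginary part has integral $\pi$. Stone's formula and Fatou's lemma give the claim for open intervals, and hence for all intervals.
\end{proof}

If $p$ is the joint density of $(\omega_x)_{x\in S}$, then shifting one variable at a time gives
\begin{equation}\label{shift}
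\norm{p(\cdot+s\chi_S)-p}_{L^1}\le\abs S\norm\rho_{BV}\abs s .
\end{equation}

\begin{lemma}\label{lemW}
Let $K$ be $H_{\Lambda_L}$ or $H_\bB$, let $\bx$ be one of its configurations, and let $I$ be a finite union of intervals.
\begin{itemize}
\item[(i)] If the site $x$ is occupied in $\bx$, then $\E_{\omega_x}\scal{\delta_\bx,\chi_I(K)\delta_\bx}\le\norm\rho_\infty\abs I$.
\item[(ii)] Suppose that $\bx$ has particles both inside and outside a block $B$. Let $\mathcal A$ be an event invariant under $\omega\mapsto\omega+t\chi_B$ for all $t\in\R$. Then
\[
\E\set{\mathbf 1_{\mathcal A}\scal{\delta_\bx,\chi_I(K)\delta_\bx}}\le C\big(\abs B\,\P(\mathcal A)\big)^{1/2}\abs I .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) is Lemma~\ref{lemsa} with $N=N_x$.

For (ii), fix $y_0\in B$ and write $\omega_y=t+\zeta_y$ for $y\in B$, with $\zeta_{y_0}=0$. Let $p(t,\zeta)$ be the joint density, $\bar p(\zeta)=\int p(t,\zeta)\,\d t$ and $p^*(\zeta)=\operatorname{ess\,sup}_tp(t,\zeta)$. For $s>0$ and every $t$,
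\[
\frac1s\int_t^{t+s}p(u,\zeta)\,\d u\le\frac1s\int_\R\abs{p(u+s,\zeta)-p(u,\zeta)}\d u .
\]
Letting $s\to0$ and using Fatou's lemma and \eqref{shift}, we get $\int p^*\,\d\zeta\le\abs B\norm\rho_{BV}$. So for $T>0$ the event $\mathcal S=\set{p^*(\zeta)>T\bar p(\zeta)}$ has probability at most $\abs B\norm\rho_{BV}/T$.

The event $\mathcal S$ depends only on the potential in $B$. By (i), applied at an occupied site outside $B$, it contributes at most $C\abs B\abs I/T$. The event $\mathcal A\setminus\mathcal S$ does not depend on $t$, and on it the conditional density of $t$ is at most $T$. By Lemma~\ref{lemsa} with $N=\sum_{y\in B}N_y$, it contributes at most $T\,\P(\mathcal A)\abs I$. We conclude by optimizing over $T$.
\end{proof}

\section{Approximation of the density of states}\label{appD}

Recall that $\tilde\nu_\ell$ is the density of $\ell^{-d}\,\E\tr\chi_\cdot(h_{\Lambda_\ell})$. We compare successive volumes, in the manner of \cite{DKM}.

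\begin{lemma}\label{lemdos}
Assume \eqref{loc}. Then $\norm{\tilde\nu_\ell^{*n}-\nu_n}_\infty\le Cn/\ell$ for all $n\ge2$.
\end{lemma}

\begin{proof}
Let $x\in\Lambda_\ell$, and let $G$ be either $\Lambda_\ell$ or $\Z^d$. For $k\ge0$ put
\[
G_k=G\cap(x+[-k,k]^d),\qquad f_k(t)=\E\scal{\delta_x,\e^{-ith_{G_k}}\delta_x}.
\]
Adding $\pi/t$ to the potential on $G_k$ reverses the sign of the matrix element. So \eqref{shift} gives $\abs{f_k(t)}\le C(k+1)^d/\abs t$. The sites of $G_k$ adjacent to $G_{k+1}\setminus G_k$ are at distance $k$ from $x$. So Duhamel's formula and \eqref{loc} give $\abs{f_{k+1}(t)-f_k(t)}\le C(k+1)^d\abs t\e^{-\mu k}$. Using the second bound for $\abs t\le\e^{\mu k/2}$ and the first one otherwise, we obtain
\[
\norm{f_{k+1}-f_k}_{L^2}\le C(k+1)^d\e^{-\mu k/4}.
\]

The sequences $f_k$ for the two choices of $G$ agree while $k<\dist(x,\Z^d\setminus\Lambda_\ell)$. Their limits are the Fourier transforms of $\E\scal{\delta_x,\chi_\cdot(h_{\Lambda_\ell})\delta_x}$ and of $\nu$. These limits therefore differ in $L^2$ by at most $C\exp(-\mu\dist(x,\Z^d\setminus\Lambda_\ell)/8)$. Averaging over $x$ and using Plancherel's theorem gives $\norm{\tilde\nu_\ell-\nu}_{L^2}\le C/\ell$.

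Finally, $\tilde\nu_\ell^{*n}-\nu^{*n}$ is a sum of $n$ terms $(\tilde\nu_\ell-\nu)*q$. Here $q$ is a convolution of $n-1\ge1$ probability densities, each bounded by $\norm\rho_\infty$, so $\norm q_{L^2}\le\norm\rho_\infty^{1/2}$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\end{document}
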